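\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath,amsthm}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Conjecture}[Proposition]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Affine isoperimetric inequalities in hermitian integral geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the complex analogue of Lutwak's inequality for affine quermassintegrals, with its equality cases, for projections of $\C^n$ onto complex lines and onto complex hyperplanes, and for projections of every dimension when $n\le 4$. No convexity is assumed. The case of lines is a Blaschke--Santal\'o inequality in which areas of projections replace widths. We obtain it from the Plancherel formula and a second result: in the plane, the disk maximizes the polyharmonic torsion of every order among sets of given area.
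\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}
Write $|A|$ for the Lebesgue measure of a set $A$ in the euclidean space under consideration, $\omega_j$ for the volume of the unit ball of $\R^j$, and $P_E$ for the orthogonal projection onto a subspace $E$. By Kubota's formula, the intrinsic volumes of a convex body $K\subset\R^n$ are, up to constants, the averages of $|P_EK|$ over the real Grassmannians. Among bodies of given volume, balls minimize these averages. Lutwak \cite{lu88} conjectured a stronger and affine invariant statement: among bodies of given volume, ellipsoids maximize the average of $|P_EK|^{-n}$. For lines this amounts to the Blaschke--Santal\'o inequality for symmetric bodies, and for hyperplanes it is Petty's projection inequality. The general case was proved by Milman and Yehudayoff \cite{miye23}.

Hermitian integral geometry has its own version of Kubota's averages. Let $\Gr^\C_k=\Gr_k^\C(\C^n)$ be the Grassmannian of complex $k$-planes, with its invariant probability measure $dE$. The mean projection volumes
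$$
C_{2k,k}(K):=\int_{\Gr^\C_k}|P_EK|\,dE
$$
belong to one of Alesker's bases of the unitary-invariant valuations \cite{ale03}. By the work of Bernig and Fu \cite{befu11}, each of them spans an extreme ray of the Crofton-positive cone. As in the real case, the mean of order $-n$ is invariant under volume preserving complex affine maps (cf.\ \cite{gr91}). The counterpart of Lutwak's conjecture was put forward by Saroglou and Wannerer \cite{sawa24}. By a {\bf complex ellipsoid} we mean the image of the unit ball under an invertible complex affine map.

\begin{Conjecture}\label{conjecture}
Let $1\le k\le n-1$. For every convex body $K\subset \C^n$ of positive volume,
\begin{equation}\label{main inequality}
\int_{\Gr^\C_k}|P_EK|^{-n}\,dE\ \le\ \frac{\omega_{2n}^{\,k}}{\omega_{2k}^{\,n}}\;|K|^{-k},
\end{equation}
with equality only for complex ellipsoids.
\end{Conjecture}

By H\"older's inequality, \eqref{main inequality} is stronger than the sharp lower bound for $C_{2k,k}$ in terms of the volume.

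The known case is that of $k=1$ and $K$ the unit ball of a complex norm. Then the projections are disks, and \eqref{main inequality} is the Blaschke--Santal\'o inequality in $\R^{2n}$. A general body cannot be reduced to this case by taking the Minkowski average of the $e^{i\theta}K$. That operation preserves the perimeters of the projections and so increases their areas, which is the wrong direction. Steiner symmetrization, on which \cite{miye23} rests, does not respect the complex structure; see \cite{sawa24}, where the corresponding inequalities for sections are proved. The complex Petty inequality of Haberl \cite{ha19} concerns a different functional.

\subsection{Results of the present paper}
Our results are the following.

\begin{enumerate}
\item {\bf Projection inequalities.} We prove Conjecture \ref{conjecture} in the two cases that correspond to the inequalities of Blaschke--Santal\'o and Petty, and in all cases in dimension $n\le4$. The proof applies to arbitrary compact sets.

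\begin{Theorem}\label{main theorem}
Let $n\ge2$, and suppose that $k=1$, or $k=n-1$, or $(n,k)=(4,2)$. Then \eqref{main inequality} holds for every compact set $K\subset\C^n$ of positive volume. Equality holds for complex ellipsoids. Conversely, if equality holds then $K$ differs from a complex ellipsoid by a null set.
\end{Theorem}

For $k=1$ the inequality reads
$$
|K|\int_{\C P^{n-1}}|P_EK|^{-n}\,dE\le\frac1{n!}.
$$

\item {\bf An uncertainty principle for the complex Radon transform.} Theorem \ref{main theorem} is a special case of an inequality for functions. Given $f\in L^1(\C^n)$, define its {\bf marginal} on $E$ and its {\bf shadow} in $E$ by
$$
f_E(y):=\int_{E^\perp}f(y+w)\,dw,\qquad A_E(f):=\{y\in E: f_E(y)\neq0\}.
$$

\begin{Theorem}\label{function theorem}
Let $n,k$ be as in Theorem \ref{main theorem}, and let $f\in L^2(\C^n)$ have bounded support and nonzero integral. Then
$$
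\int_{\Gr^\C_k}|A_E(f)|^{-n}\,dE\ \le\ \frac{\omega_{2n}^{\,k}}{\omega_{2k}^{\,n}}\left(\frac{\int|f|^2}{|\int f|^2}\right)^{k}.
$$
\end{Theorem}

\item {\bf Saint-Venant inequalities of all orders.} The case $k=1$ of Theorem \ref{function theorem} in $\C^n$ rests on a planar inequality of order $n-1$. For a bounded open set $U\subset\R^2$ and $m\geq 1$, the {\bf torsion of order $m$} is
$$
T_m(U):=\sup_{0\neq\rho\in H^m_0(U)}\frac{|\int\rho|^2}{\int|\nabla^m\rho|^2}.
$$
It equals the integral of the solution of the Dirichlet problem $(-\Delta)^m\rho=1$.

\begin{Theorem}\label{torsion theorem}
For every $m\ge1$ and every bounded open set $U\subset\R^2$,
$$
T_m(U)\le\frac{|U|^{m+1}}{(4\pi)^m\,(m+1)\,(m!)^2}.
$$
Equality holds for disks, and only for sets that differ from a disk by a null set.
\end{Theorem}

The case $m=1$ is Saint-Venant's conjecture, proved by P\'olya \cite{po48}. The case $m=2$ is the recent theorem of Ashbaugh, Bucur, Laugesen and Leylekian \cite{abll25} on clamped plates, which holds in every dimension. To our knowledge the cases $m\ge3$ are new. Our proof does not rearrange $\rho$. It uses a sharp bound for the distribution function of the Cauchy transform of a set (Lemma \ref{distribution lemma}), which refines an inequality of Ahlfors and Beurling \cite{ahbe50}.
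\end{enumerate}

The idea of combining the Plancherel formula in polar coordinates with an extremal problem on each line through the origin is due to Bianchi and Kelly \cite{bike15}, who used it to reprove the real Blaschke--Santal\'o inequality for symmetric bodies. Their extremal problem concerns intervals. Ours involves an unknown planar set, which is why Theorem \ref{torsion theorem} is needed.

We do not prove Conjecture \ref{conjecture} in full: the range $2\le k\le n-2$, $n\ge5$, remains open. Section \ref{remarks section} explains what our method would require there.

\section{Marginals and the Plancherel formula}

\subsection{Notation}
The hermitian product of $\C^n$ is denoted by $\langle\cdot,\cdot\rangle$, and $\det$ is always the complex determinant. On any hermitian space we put
$$
\widehat f(\xi):=\int e^{-2\pi i\re\langle x,\xi\rangle}f(x)\,dx.
$$
The Fourier transform of a marginal $f_E$ is then the restriction of $\widehat f$ to $E$. We write $\one_A$ for the indicator function of $A$, and
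$$
\beta_m(z):=(1-|z|^2)_+^m,\qquad z\in\C^k.
$$
If $B$ is the unit ball of $\C^n$ and $E\in\Gr^\C_k$, then
\begin{equation}\label{ball marginal}
(\one_B)_E=\omega_{2n-2k}\,\beta_{n-k}.
\end{equation}

\subsection{The affine energy}

\begin{Definition}
For $\rho\in L^1(\C^k)$ and an integer $m\geq1$, put
\begin{align*}
J_m(\rho)&:=\int_{\C^k}|\xi|^{2m}\,|\widehat\rho(\xi)|^2\,d\xi,\\
D_m(\rho)&:=\int_{(\C^k)^k}|\det(\xi_1,\dots,\xi_k)|^{2m}\prod_{j=1}^k|\widehat\rho(\xi_j)|^2\,d\xi_1\cdots d\xi_k.
\end{align*}
We call $D_m(\rho)\in[0,\infty]$ the {\bf affine energy} of order $m$.
\end{Definition}

Changing variables in the integral shows that $D_m(\rho\circ T)=D_m(\rho)$ for every volume preserving complex affine map $T$. In particular $D_m$ is defined for functions on any $k$-dimensional hermitian space. If $k=1$ then $D_m=J_m$.

\begin{Lemma}\label{finite energy}
If $\int\rho\ne0$ and $D_m(\rho)<\infty$, then $\rho$ belongs to the Sobolev space $H^m(\C^k)$.
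\end{Lemma}

\begin{proof}
The function $\widehat\rho$ is bounded, and $|\widehat\rho|$ is bounded away from zero on some ball $B'$ about the origin. By unitary invariance, the integral of $|\det(\xi_1,\dots,\xi_k)|^{2m}$ over $\xi_2,\dots,\xi_k\in B'$ is a positive multiple of $|\xi_1|^{2m}$. Hence $J_m(\rho)<\infty$.
\end{proof}

\begin{Proposition}\label{plancherel}
There is a constant $b_{n,k}>0$ such that for all $f\in L^1(\C^n)\cap L^2(\C^n)$
$$
\int_{\Gr^\C_k}D_{n-k}(f_E)\,dE=b_{n,k}\left(\int|f|^2\right)^k.
$$
\end{Proposition}

\begin{proof}
We use the complex Blaschke--Petkantschin formula: for measurable $\Psi\ge0$ on $(\C^n)^k$,
$$
\int_{\Gr^\C_k}\int_{E^k}\Psi(\xi_1,\dots,\xi_k)\,|\det\nolimits_E(\xi_1,\dots,\xi_k)|^{2(n-k)}\,d\xi\,dE=b_{n,k}\int_{(\C^n)^k}\Psi.
$$
To see it, note that both sides define measures on the $n\times k$ matrices of rank $k$. Both are invariant under $U(n)$, and both are multiplied by $|\det g|^{2n}$ under the right action of $g\in GL(k,\C)$. Since $U(n)\times GL(k,\C)$ acts transitively, they are proportional.

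Now take $\Psi=\prod_j|\widehat f(\xi_j)|^2$ and apply Plancherel's theorem.
\end{proof}

\section{Saint-Venant inequalities in the plane}

In this section $A\subset\C$ is a bounded measurable set, and $\partial=\frac12(\partial_x-i\partial_y)$, $\dbar=\frac12(\partial_x+i\partial_y)$.

\subsection{The Cauchy transform of a set}
Put
$$
G_A(z):=\frac1\pi\int_A\frac{dw}{z-w},
$$
where $dw$ is the area element. We recall that $G_A$ is continuous and that $\dbar G_A=\one_A$ in the sense of distributions. Moreover, the real function
$$
V_A(z):=\frac1\pi\int_A\log|z-w|^2\,dw
$$
is of class $C^1$, is harmonic outside the closure of $A$, and satisfies $\partial V_A=G_A$. If $A$ is a disk with center $z_0$, then $G_A(z)=\bar z-\bar z_0$ on $A$.

\begin{Lemma}[Ahlfors--Beurling \cite{ahbe50}]\label{ab lemma}
If $|A|=\pi R^2$ then $|G_A|\le R$ everywhere. If equality holds at some point, then $A$ differs from a disk by a null set.
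\end{Lemma}

\begin{proof}
Let $R>0$. After a translation and a rotation we may assume that the point in question is $0$ and that $G_A(0)\ge0$. Then $\pi G_A(0)=\int_A\re(-1/w)\,dw$. Among sets of area $\pi R^2$, this integral is maximized precisely by the superlevel set $\{\re(-1/w)>\frac1{2R}\}$, up to null sets. That set is the disk of radius $R$ with center $-R$, and the maximal value is $\pi R$.
\end{proof}

The next lemma is the key step.

\begin{Lemma}\label{distribution lemma}
Let $|A|=\pi R^2>0$, and put $B_t:=\{z\in A:|G_A(z)|\ge t\}$. Then
\begin{equation}\label{distribution}
|B_t|\le\pi(R^2-t^2),\qquad 0<t<R.
\end{equation}
Consequently, for every $m\ge1$,
\begin{equation}\label{moment bound}
\int_A|G_A|^{2m}\le\frac{\pi R^{2m+2}}{m+1}.
\end{equation}
Equality in \eqref{moment bound} implies that $A$ differs from a disk by a null set.
\end{Lemma}

\begin{proof}
Fix $t$ and write $B=B_t$. We may assume that $|B|>0$. Then $V_B\to+\infty$ at infinity, so the set $M$ of points where $V_B$ attains its minimum is compact and nonempty. If $M$ were disjoint from the closure $\overline B$, then $V_B$ would be harmonic near $M$, and $M$ would be open by the minimum principle. This is impossible, so there is a point $z_0\in M\cap\overline B$.

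At this point $G_B(z_0)=\partial V_B(z_0)=0$. On the other hand $|G_A(z_0)|\ge t$, by continuity. Since $G_A=G_B+G_{A\setminus B}$, Lemma \ref{ab lemma} gives
\begin{equation}\label{chain}
t\le|G_A(z_0)|=|G_{A\setminus B}(z_0)|\le\sqrt{|A\setminus B|/\pi}.
\end{equation}
This is \eqref{distribution}. As $B_t$ is empty for $t>R$, it follows that
$$
\int_A|G_A|^{2m}=\int_0^R2m\,t^{2m-1}|B_t|\,dt\le\int_0^R2m\,t^{2m-1}\pi(R^2-t^2)\,dt=\frac{\pi R^{2m+2}}{m+1}.
$$

If equality holds, then it holds in \eqref{distribution} for almost every $t\in(0,R)$. For these $t$ it holds throughout \eqref{chain}, so $A\setminus B_t$ is a disk of radius $t$ up to a null set. Since $|B_t|\to0$ as $t\uparrow R$, the set $A$ is a disk up to a null set.
\end{proof}

\subsection{The inequality of order $m$}

\begin{Proposition}\label{planar proposition}
Let $m\ge1$, and suppose that $\rho\in H^m(\C)$ vanishes almost everywhere outside $A$. Then
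\begin{equation}\label{planar inequality}
\left|\int\rho\,\right|^2\le\frac{|A|^{m+1}}{\pi^m\,(m+1)\,(m!)^2}\int|\partial^m\rho|^2.
\end{equation}
If $\rho\neq0$, then equality holds if and only if, up to null sets, $A$ is a disk $\{|z-z_0|\le R\}$ and $\rho$ is a multiple of $(R^2-|z-z_0|^2)^m_+$.
\end{Proposition}

\begin{proof}
Write $G=G_A$. If $\varphi\in H^1(\C)$ has compact support and $j\geq1$, then
\begin{equation}\label{parts}
\int G^j\,\dbar\varphi=-j\int_A G^{j-1}\varphi.
\end{equation}
Indeed, the mollifications $G_\epsilon$ converge to $G$ locally uniformly and $\dbar G_\epsilon\to\one_A$ in $L^2$, so we may integrate by parts for $G_\epsilon$ and pass to the limit.

The gradient of an $H^1$ function vanishes almost everywhere on its zero set. Hence $\dbar^j\rho=0$ almost everywhere outside $A$, for $0\le j\le m$. Applying \eqref{parts} with $\varphi=\dbar^{j-1}\rho$ for $j=m,m-1,\dots,1$, we obtain
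\begin{equation}\label{key identity}
\int_A G^m\,\dbar^m\rho=(-1)^m\,m!\int\rho.
\end{equation}
By Plancherel's theorem, $\dbar^m\rho$ and $\partial^m\rho$ have the same $L^2$ norm. Thus \eqref{planar inequality} follows from \eqref{key identity}, the Cauchy--Schwarz inequality and \eqref{moment bound}.

Suppose that equality holds and $\rho\ne0$. By Lemma \ref{distribution lemma} we may assume that $A=\{|z-z_0|\le R\}$, so that $G=\bar z-\bar z_0$ on $A$. Equality in the Cauchy--Schwarz inequality means that $\dbar^m\rho$ is a multiple of $(z-z_0)^m\one_A$. The function $\rho_0:=(R^2-|z-z_0|^2)_+^m$ belongs to $H^m(\C)$ and satisfies
$$
\dbar^m\rho_0=(-1)^m\,m!\,(z-z_0)^m\one_A.
$$
As $\dbar^m$ is injective on $H^m(\C)$, the function $\rho$ is a multiple of $\rho_0$. The same formula shows that $\rho_0$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion theorem}]
Extend $\rho\in H_0^m(U)$ by zero. By Plancherel's theorem $\int|\nabla^m\rho|^2=4^m\int|\partial^m\rho|^2$, so the bound is \eqref{planar inequality} with $A=U$. The supremum defining $T_m(U)$ is attained, since $T_m(U)$ is the squared norm of a continuous linear functional on a Hilbert space. The statement about equality therefore follows from Proposition \ref{planar proposition} as well.
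\end{proof}

\section{Affine Saint-Venant inequalities}

Let $A\subset\C^k$ be bounded and measurable, and let $\rho\in L^1(\C^k)$ vanish almost everywhere outside $A$, with $\int\rho\ne0$. Put
$$
Q_m(\rho,A):=\frac{|A|^{k+m}\,D_m(\rho)}{|\int\rho|^{2k}}.
$$
This quotient is unchanged if $\rho$ is multiplied by a constant. It is also unchanged under dilations and under volume preserving complex affine maps, and hence under all invertible complex affine maps. Let $\gamma_{k,m}$ be its value for $\rho=\beta_m$ and $A$ the unit ball. Since $\beta_m\in H^m$, we have $0<\gamma_{k,m}<\infty$.

\begin{Theorem}\label{affine theorem}
Suppose that $k=1$, or $m=1$, or $k=m=2$. Then
\begin{equation}\label{affine inequality}
Q_m(\rho,A)\ge\gamma_{k,m}.
\end{equation}
If $\rho\ge0$ and equality holds, then $\rho$ is a multiple of $\beta_m\circ T$ for an invertible complex affine map $T$.
\end{Theorem}

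In the proof we may assume that $D_m(\rho)<\infty$, so that $\rho\in H^m$ by Lemma \ref{finite energy}. If $k=1$ then $D_m(\rho)=\pi^{-2m}\int|\partial^m\rho|^2$, and the theorem is Proposition \ref{planar proposition}. In each of the other two cases we move $\rho$ into a position in which $D_m$ is controlled by $J_m$.

\subsection{Order one}

\begin{proof}[Proof of Theorem \ref{affine theorem} for $m=1$]
Consider the positive definite hermitian matrix
$$
M_{ij}:=\int\xi_i\bar\xi_j\,|\widehat\rho(\xi)|^2\,d\xi.
$$
Expanding the determinants gives $D_1(\rho)=k!\det M$. After composing $\rho$ with an element of $SL(k,\C)$ we may assume that $M$ is scalar, as it is for $\beta_1$. Then
$$
D_1(\rho)=k!\left(\frac{J_1(\rho)}k\right)^k,\qquad J_1(\rho)=\frac1{4\pi^2}\int|\nabla\rho|^2.
$$
After a dilation we may also assume that $|A|=\omega_{2k}$.

It remains to show that $\int|\nabla\rho|^2/|\int\rho|^2$ is minimized by $\beta_1$, which is the classical Saint-Venant inequality. The symmetric decreasing rearrangement $\rho^*$ of $|\rho|$ vanishes outside the unit ball, and $\norm{\nabla\rho^*}_2\le\norm{\nabla\rho}_2$ by the P\'olya--Szeg\H o inequality. Since $-\Delta\beta_1=4k$ in the unit ball,
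$$
4k\left|\int\rho\,\right|\le4k\int\rho^*=\int\nabla\rho^*\cdot\nabla\beta_1\le\norm{\nabla\rho}_2\norm{\nabla\beta_1}_2,
$$
with equality for $\rho=\beta_1$.

If $\rho\ge0$ gives equality, then $\rho^*$ is a multiple of $\beta_1$ and $\norm{\nabla\rho^*}_2=\norm{\nabla\rho}_2$. The gradient of $\beta_1$ is nonzero almost everywhere in the unit ball. Under these conditions the theorem of Brothers and Ziemer \cite{brzi88} states that $\rho$ is a translate of $\rho^*$.
\end{proof}

\subsection{Order two in $\C^2$}
The inequality of the next lemma is the four-dimensional case of the theorem of \cite{abll25}. We deduce it from the planar case, in the form and with the equality statement that we need. The rearrangement step follows the approach to the $k$-plane transform in \cite{ch84}.

\begin{Lemma}\label{order two}
Let $\rho\in H^2(\C^2)$ vanish almost everywhere outside the bounded measurable set $A$, with $\int\rho\neq0$. Then
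$$
\frac{|A|^2J_2(\rho)}{|\int\rho|^2}\ge\frac{\omega_4^2\,J_2(\beta_2)}{(\int\beta_2)^2}.
$$
If equality holds then $\rho$ is a multiple of $\beta_2\circ T$ for an invertible complex affine map $T$.
\end{Lemma}

\begin{proof}
For a unit vector $v\in\C^2$ and $y\in v^\perp$, put
$$
\rho_{v,y}(\zeta):=\rho(y+\zeta v),\qquad A_{v,y}:=\{\zeta\in\C:y+\zeta v\in A\}.
$$
For each $v$ and almost every $y$, the function $\rho_{v,y}$ belongs to $H^2(\C)$ and vanishes almost everywhere outside $A_{v,y}$. By Proposition \ref{planar proposition},
\begin{equation}\label{slices}
\left|\int\rho_{v,y}\right|\le(12\pi^2)^{-1/2}\,|A_{v,y}|^{3/2}\norm{\partial^2\rho_{v,y}}_2.
\end{equation}
Integrate over $y$, and over $v$ with respect to the invariant probability measure on $S^3$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\left|\int\rho\,\right|^2\le\frac{X(A)}{12\pi^2}\iint\norm{\partial^2\rho_{v,y}}_2^2\,dy\,dv,
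\qquad X(A):=\iint|A_{v,y}|^3\,dy\,dv.
\end{equation}
The double integral of $\norm{\partial^2\rho_{v,y}}_2^2$ equals
$$
\pi^4\iint|\langle v,\xi\rangle|^4\,|\widehat\rho(\xi)|^2\,d\xi\,dv=\frac{\pi^4}3J_2(\rho).
$$

To estimate $X(A)$, write three points of a complex line as $x$, $x'=x+\eta v$ and $x+\lambda\eta v$, with $\eta,\lambda\in\C$. The measure $|\eta|^2\,d\eta\,dv$ is carried by $(\eta,v)\mapsto\eta v$ to a multiple of Lebesgue measure on $\C^2$. Hence, for an absolute constant $c>0$,
$$
X(A)=c\int_\C\left(\iint\one_A(x)\,\one_A(x')\,\one_A\big((1-\lambda)x+\lambda x'\big)\,dx\,dx'\right)d\lambda.
$$
For $\lambda\ne0,1$ the inner integral is
$$
|\lambda(1-\lambda)|^{-4}\iint\one_{(1-\lambda)A}(p)\,\one_{\lambda A}(q)\,\one_A(p+q)\,dp\,dq.
$$
By the Riesz--Sobolev inequality \cite[Theorem 3.7]{lilo01}, it does not decrease when $A$ is replaced by the centered ball $A^*$ of the same volume. Thus $X(A)\le X(A^*)$, and by scaling $X(A^*)$ is a constant multiple of $|A|^2$.

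For $\rho=\beta_2$ and $A$ the unit ball, the slices $\rho_{v,y}$ are extremal in \eqref{slices}, and $\norm{\partial^2\rho_{v,y}}_2$ is a fixed multiple of $|A_{v,y}|^{3/2}$. So every step is an equality in this case, and the inequality of the lemma follows.

Now suppose that equality holds. Then it holds in the Riesz--Sobolev inequality for almost every $\lambda$. If $\lambda\notin\R$, the numbers $|1-\lambda|$, $|\lambda|$, $1$ satisfy the strict triangle inequalities. In that case Burchard's theorem \cite{bu96} states that the three sets are, up to null sets, homothetic ellipsoids. So $A$ is an ellipsoid whose centered translate is invariant under all the rotations $e^{i\theta}$. In other words, $A=\{|Tz|\le1\}$ up to a null set, for an invertible complex affine map $T$.

Equality in \eqref{slices} determines almost every slice of $\rho$ up to a factor. Equality in \eqref{cs} shows that $\int\rho_{v,y}=c'|A_{v,y}|^3$ for almost all $(v,y)$, with a constant $c'$. For fixed $v$ these two properties determine $\rho$ up to a single factor, and $\beta_2\circ T$ has both of them.
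\end{proof}

\begin{proof}[Proof of Theorem \ref{affine theorem} for $k=m=2$]
Since $|\widehat\rho|$ is bounded away from zero near the origin, the function
$$
g\mapsto\int|g\xi|^4\,|\widehat\rho(\xi)|^2\,d\xi
$$
is proper on $SL(2,\C)$. After composing $\rho$ with an element of this group, we may assume that its minimum is attained at the identity. Then
\begin{equation}\label{position}
\int|\xi|^2\,\langle H\xi,\xi\rangle\,|\widehat\rho(\xi)|^2\,d\xi=0
\end{equation}
for every traceless hermitian matrix $H$.

Let $h:\C^2\setminus\{0\}\to S^2$ be the Hopf map, with components $\langle H_j\xi,\xi\rangle/|\xi|^2$, where the $H_j$ are the Pauli matrices. It satisfies
$$
|\det(\xi,\eta)|^2=|\xi|^2|\eta|^2\;\frac{1-h(\xi)\cdot h(\eta)}2.
$$
Let $\nu$ be the image under $h$ of the probability measure $J_2(\rho)^{-1}|\xi|^4|\widehat\rho(\xi)|^2\,d\xi$. By \eqref{position} its barycenter is $0$. Its matrix $S$ of second moments is symmetric of size $3$ and has trace $1$. Therefore
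$$
\frac{D_2(\rho)}{J_2(\rho)^2}=\frac14\iint(1-p\cdot q)^2\,d\nu(p)\,d\nu(q)=\frac{1+\tr S^2}4\ge\frac13.
$$
Equality holds for $\beta_2$, for which $\nu$ is uniform. The theorem now follows from Lemma \ref{order two}.
\end{proof}

\section{The projection inequalities}

\subsection{Proofs of the main theorems}
Put $m:=n-k$. The pairs $(n,k)$ of Theorem \ref{main theorem} correspond exactly to the pairs $(k,m)$ of Theorem \ref{affine theorem}.

\begin{proof}[Proof of Theorem \ref{function theorem}]
For each $E\in\Gr^\C_k$ the marginal $f_E$ is integrable, has the same integral as $f$, and vanishes outside the bounded set $A_E(f)$. By Theorem \ref{affine theorem},
\begin{equation}\label{fiberwise}
\gamma_{k,m}\left|\int f\right|^{2k}|A_E(f)|^{-n}\le D_m(f_E).
\end{equation}
Integrating over $E$ and using Proposition \ref{plancherel}, we obtain
\begin{equation}\label{integrated}
\gamma_{k,m}\left|\int f\right|^{2k}\int_{\Gr^\C_k}|A_E(f)|^{-n}\,dE\le b_{n,k}\left(\int|f|^2\right)^k.
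\end{equation}
If $f$ is the indicator function of the unit ball, then \eqref{fiberwise} is an equality for all $E$, by \eqref{ball marginal}. So \eqref{integrated} is an equality in this case, which shows that $b_{n,k}/\gamma_{k,m}=\omega_{2n}^k/\omega_{2k}^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Take $f=\one_K$. Since $A_E(f)\subset P_EK$, the inequality follows from Theorem \ref{function theorem}.

If $K$ is a complex ellipsoid, then each $f_E$ is a multiple of $\beta_m\circ T_E$ for an invertible complex affine map $T_E:E\to\C^k$, and $A_E(f)$ equals $P_EK$ up to a null set. So equality holds in \eqref{fiberwise} for all $E$, and hence in \eqref{main inequality}.

Conversely, suppose that equality holds in \eqref{main inequality}. Then it holds in \eqref{fiberwise} for almost every $E$. By Theorem \ref{affine theorem}, the probability density $f_E/|K|$ is then a multiple of some $\beta_m\circ T_E$. A probability density of this form is determined by its mean and its hermitian covariance matrix.

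Let $K'$ be the complex ellipsoid whose uniform probability measure has the same mean and the same hermitian covariance matrix as that of $K$. The marginals of $\one_{K'}/|K'|$ are of the same form, so they agree with those of $\one_K/|K|$ for almost every $E$. Thus the Fourier transforms of these two densities agree on a dense subset of $\C^n$, and by continuity everywhere. It follows that $\one_K/|K|=\one_{K'}/|K'|$ almost everywhere, so $K$ and $K'$ differ by a null set.
\end{proof}

\subsection{Two remarks}\label{remarks section}
First, Conjecture \ref{conjecture} has a quaternionic counterpart \cite{sawa24}, and its inequality in the quaternionic plane follows in the same way. Polar coordinates give
$$
\int_{\mathbb HP^1}J_2(f_E)\,dE=c\int_{\mathbb H^2}|f|^2
$$
for a constant $c>0$, and the marginals of the unit ball are multiples of $\beta_2$. Applying Lemma \ref{order two} in each quaternionic line $E\cong\C^2$, and evaluating the constant on the ball, we find
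$$
|K|\int_{\mathbb HP^1}|P_EK|^{-2}\,dE\le\frac{\omega_8}{\omega_4^2}
$$
for all compact sets $K\subset\mathbb H^2$ of positive volume.

Second, the restriction on $(n,k)$ in Theorems \ref{main theorem} and \ref{function theorem} enters only through Theorem \ref{affine theorem}. The inequality \eqref{affine inequality} for any further pair $(k,m)$ would give \eqref{main inequality} for $k$-planes in $\C^{k+m}$, again for arbitrary compact sets. We do not know whether \eqref{affine inequality} holds for all $k$ and $m$.

\end{document}
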